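\documentclass[12pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\rest}{\restriction}
\newcommand{\cp}{\mathrm{crit}}
\newcommand{\lh}{\mathrm{lh}}
\newcommand{\rge}{\mathrm{rge}}
\newcommand{\Ult}{\mathrm{Ult}}
\newcommand{\Coll}{\mathrm{Coll}}
\newcommand{\Ord}{\mathrm{Ord}}
\newcommand{\ZF}{\mathsf{ZF}}
\newcommand{\ZFC}{\mathsf{ZFC}}
\newcommand{\AD}{\mathsf{AD}}
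\newcommand{\DC}{\mathsf{DC}}
\newcommand{\Pmax}{\mathbb{P}_{\max}}

\title{The consistency of the Axiom of Determinacy\\ with very large cardinals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Large cardinals imply that the Axiom of Determinacy ($\AD$) holds in inner models such as $L(\bR)$, but the stronger large cardinals are lost in passing to these models.

We show that large cardinals also yield \emph{outer} models of determinacy. If there is a proper class of Woodin cardinals, then collapsing one of them adds a set of reals $\sigma$ such that the symmetric extension $V(\sigma)$ satisfies $\ZF+\DC+\AD^+$. If there are also two supercompact cardinals, then some symmetric extension satisfies $\AD_\bR$.

It follows that $\AD$ is consistent with extendible cardinals, with a nontrivial elementary embedding of $V_{\lambda+2}$ into itself, and with a Reinhardt cardinal, in each case relative to a large cardinal hypothesis of the same kind. It also follows that Woodin's axiom $(*)^{++}$ and the determinacy of all ordinal definable sets of reals can be obtained by set forcing from a proper class of Woodin cardinals. No iteration hypothesis is assumed.
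\end{abstract}

\tableofcontents

\section{Introduction}

Mycielski and Steinhaus proposed the Axiom of Determinacy as an alternative to the Axiom of Choice. The work of Martin, Steel and Woodin later gave it a place inside $\ZFC$: if there are enough large cardinals, then $\AD$ holds in $L(\bR)$ and in many larger inner models. The large cardinals that produce these models are not, in general, visible in them. So this work leaves open whether a universe of determinacy can itself contain a supercompact or an extendible cardinal\footnote{Without choice, we always understand large cardinals through elementary embeddings, as in \cite{BKW}. For example, $\kappa$ is extendible if for every $\alpha>\kappa$ there is an elementary $j:V_\alpha\to V_\beta$ with $\cp(j)=\kappa$ and $j(\kappa)>\alpha$. Such cardinals lie above $\Theta$. The existence of normal fine ultrafilters on $\wp_{\omega_1}(X)$ is a different matter.}.

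In this paper we show that it can. We reach $\AD$ by enlarging $V$, and we do so with a forcing that is small compared to the cardinals we wish to keep. We first fix some terminology.

By a \emph{real} we mean a subset of $V_\omega$, so that $\bR=V_{\omega+1}$. We write $\Gamma^\infty$ for the collection of universally Baire sets of reals \cite{FMW}. The axiom $\AD^+$ is Woodin's strengthening of $\AD$ (see \cite{LarsonAD}), and $\AD_\bR$ is determinacy for games whose moves are reals.

\begin{definition}
Suppose $M$ is a transitive model of $\ZF$ and $a$ is a transitive set in a set generic extension of $M$. Then $M(a)$ is the least transitive model of $\ZF$ that includes $M\cup\{a\}$.
\end{definition}

By a theorem of Grigorieff \cite{Grigorieff}, the models $V(a)$ are symmetric extensions of $V$. Our main result is the following.

\begin{theorem}\label{main}
Assume $\ZFC$ and that there is a proper class of Woodin cardinals. Let $\delta$ be a sufficiently large Woodin cardinal and let $G\subseteq\Coll(\omega,\delta)$ be $V$-generic. Then there is a set of reals $\sigma\in V[G]$ such that $\sigma=\bR^{V(\sigma)}$ and
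\begin{center}
$V(\sigma)\models\ZF+\DC+\AD^+$.
\end{center}
\end{theorem}

\begin{theorem}\label{mainreal}
Assume in addition that there are two supercompact cardinals. Then there is a transitive $a\in V[G]$ such that $V(a)\models\ZF+\DC+\AD_\bR$.
\end{theorem}

\begin{corollary}\label{consistency}\
\begin{enumerate}
\item If $\ZFC$ is consistent with a proper class of extendible cardinals, then so is $\ZF+\DC+\AD_\bR$.
\item If $\ZFC+I_0$ is consistent, then $\ZF+\AD^+$ is consistent with a nontrivial elementary embedding $k:V_{\lambda+2}\to V_{\lambda+2}$.
\item If $\ZF$ is consistent with a Reinhardt cardinal $\kappa$ such that $V_\kappa$ satisfies the Axiom of Choice, then $\ZF+\AD^+$ is consistent with a Reinhardt cardinal.
\end{enumerate}
\end{corollary}

Theorem \ref{main} also says something about ordinary forcing extensions. Woodin's axiom $(*)^{++}$ \cite{WoodinBook} asserts that there are $\Gamma\subseteq\wp(\bR)$ and $H\subseteq\Pmax$ such that $L(\Gamma,\bR)\models\AD^+$, the filter $H$ is generic over $L(\Gamma,\bR)$, and $\wp(\bR)\subseteq L(\Gamma,\bR)[H]$.

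\begin{corollary}\label{forcing}
Assume $\ZFC$ and that there is a proper class of Woodin cardinals. Then there is a set generic extension in which $(*)^{++}$ holds and every set of reals that is ordinal definable from a real is determined.
\end{corollary}

The rest of the introduction places these results among earlier ones and describes the proof.

\bigskip\noindent\textbf{Models of determinacy}\medskip

The standard source of models of $\AD^+$ is Woodin's Derived Model Theorem \cite{DMT}. One collapses everything below a limit $\lambda$ of Woodin cardinals, forms the symmetric extension $V(\bR^*)$, and passes to an inner model of it. The last step cannot be omitted, because in $V(\bR^*)$ either $\omega_1$ is singular or it splits into two stationary sets. It is at this step that $V$ and its large cardinals are discarded.

Much recent work builds larger inner models of determinacy. We mention the model of Larson, Sargsyan and Wilson \cite{LSW} and the extensions of $L(\Gamma^\infty,\bR)$ studied by M\"uller and Sargsyan \cite{MullerSargsyan}. Most recently Koschat \cite{Koschat}, building on Poveda \cite{Poveda}, proved determinacy in the Chang model over $\Gamma^\infty$ with its club filters. None of these models is known to contain an extendible cardinal.

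One can place large cardinals above $\Theta$ by working with iterable mice. That method stops where the published iterability proofs stop, a little past a Woodin limit of Woodin cardinals \cite{Neeman}. As far as we know, no large cardinal hypothesis was previously known to give the consistency of $\AD$ with a supercompact cardinal.

\bigskip\noindent\textbf{The axiom $(*)^{++}$}\medskip

Asper\'o and Schindler \cite{AS} proved that $\mathsf{MM}^{++}$ implies Woodin's axiom $(*)$, so that $(*)$ can be forced from a supercompact cardinal. This route does not lead to $(*)^{++}$, which by \cite{WoodinStar} fails in the known models of $\mathsf{MM}^{++}$. Conclusions like Corollary \ref{forcing} were expected to follow from Woodin's $\Omega$ Conjecture, which he derived from iteration hypotheses \cite{SEM}. Our proof assumes neither.

\bigskip\noindent\textbf{Iterability}\medskip

We prove Theorem \ref{main} for a countable hull $N$ of $V$ and then appeal to elementarity. For each countable set of reals $\sigma$ we use a version of Woodin's genericity iteration to find an iterate $N_\sigma$ of $N$ over which $\sigma$ is generic. The model $N_\sigma$ must depend only on the set $\sigma$, not on an enumeration of it, and the dependence must be universally Baire. Given this, undetermined sets in the models $N_\sigma(\sigma)$ could be averaged, by means of the club filter, into an undetermined universally Baire set.

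So we need a canonical iteration strategy for $N$, and for this we prove the required case of the Unique Branch Hypothesis of Martin and Steel \cite{IT}. Some restriction on the trees is necessary, by counterexamples of Woodin \cite{SEM} and of Neeman and Steel \cite{NS}. The proof is in Section \ref{sec:unique} and uses a composition argument in the style of Feferman and Vaught \cite{FV}. The passage from unique branches to universally Baire strategies is known from work of Martin, Steel and Windszus (see \cite{IT,DMT,SteelBook}). We prove the form that we use in Section \ref{sec:iter}.

\section{An overview of nice iteration trees}

We work in $\ZFC$ unless we say otherwise. For a transitive model $M$ we write $M|\eta$ for $V_\eta^M$. Our reference for iteration trees is \cite{IT}.

\begin{definition}
A short extender $E$ with critical point $\mu$ and length $\lambda$ is \textbf{nice} if $V_\lambda\subseteq\Ult(V,E)$ and $\lambda$ is an inaccessible cardinal that is not a limit of inaccessible cardinals. We identify $E$ with
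\[\{(s,X): s\in V_\lambda,\ X\subseteq V_\mu,\ s\in i_E(X)\}\subseteq V_\lambda.\]
An iteration tree $\T$ with models $M_\alpha$, extenders $E_\alpha$ and embeddings $i_{\alpha\gamma}$ is \textbf{nice} if
\begin{enumerate}
\item $E_\alpha$ is nice in $M_\alpha$,
\item the lengths $\lambda_\alpha$ of the $E_\alpha$ are strictly increasing, and
\item the $\T$-predecessor of $\alpha+1$ is the least $\xi$ with $\cp(E_\alpha)<\lambda_\xi$.
\end{enumerate}
\end{definition}

All models of an iteration tree are wellfounded. In a \emph{putative} tree the last model may be illfounded. We will need the following.

\begin{theorem}\label{iterability}
Let $\T$ be a countable putative nice tree on $V$. If $\T$ has limit length, then it has exactly one cofinal wellfounded branch. Otherwise its last model is wellfounded.
\end{theorem}

The proof occupies Sections \ref{sec:unique} and \ref{sec:exist}. Here we collect the basic properties of a nice tree $\T$ on $V$. We treat a cofinal wellfounded branch as a further limit node, lying above all ordinals less than $\lh(\T)$. Put $\nu_0=\omega$, and $\nu_\gamma=\sup_{\xi<\gamma}\lambda_\xi$ for the other nodes $\gamma$.
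\begin{enumerate}[(T1)]
\item If $\xi\leq\gamma$ then $M_\xi|\lambda_\xi=M_\gamma|\lambda_\xi$. The models $M_{\xi+1}$ and $\Ult(M_\xi,E_\xi)$ have the same subsets of $M_\xi|\lambda_\xi$. In particular, $\lambda_\xi$ is inaccessible in all later models.
\item $\nu_\alpha<\lambda_\alpha$. If $\alpha<_\T\gamma$ then $\cp(i_{\alpha\gamma})$ is inaccessible in $M_\alpha$ and lies in $[\nu_\alpha,\lambda_\alpha)$. It is greater than $\nu_\alpha$ if $\alpha$ is a successor.
\item Every element of $M_\gamma$ has the form $i_{0\gamma}(f)(s)$ with $f\in V$ and $s\in M_\gamma|\nu_\gamma$.
\end{enumerate}
These are standard. The strict inequalities involving $\nu_\alpha$ hold because no $\lambda_\xi$ is a limit of inaccessible cardinals.

Say that $M$ is \emph{$\eta$-covering} if every countable subset of $M$ is contained in the range of some $g\in M$ with domain $M|\eta$. In that case, every regular cardinal of $M$ above the $M$-cardinality of $M|\eta$ has uncountable cofinality in $V$.

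\begin{lemma}\label{cover}
Each $M_\gamma$ is $\nu_\gamma$-covering, and each $M_{\alpha+1}$ is $\nu_\alpha$-covering. Each $\lambda_\alpha$ has uncountable cofinality in $V$.
\end{lemma}
\begin{proof}
Let $x_n=i_{0\gamma}(f_n)(s_n)$ for $n<\omega$, as in (T3). The function $(n,s)\mapsto i_{0\gamma}(f_n)(s)$ is computed from $i_{0\gamma}((f_n:n<\omega))$, so it belongs to $M_\gamma$. This proves the first claim, and with (T2) the third.

If $\gamma=\alpha+1$, then the $s_n$ lie in $M_\alpha|\lambda_\alpha$. By the first claim they lie in the range of some $g:M_\alpha|\nu_\alpha\to M_\alpha|\lambda_\alpha$ with $g\in M_\alpha$. Since $\lambda_\alpha$ is inaccessible in $M_\alpha$, we have $g\in M_\alpha|\lambda_\alpha\subseteq M_\gamma$. Now use $(n,s)\mapsto i_{0\gamma}(f_n)(g(s))$.
\end{proof}

\section{Uniqueness of wellfounded branches}\label{sec:unique}

This section is devoted to the next proposition.

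\begin{proposition}\label{unique}
A countable nice tree on $V$ has at most one cofinal wellfounded branch.
\end{proposition}

Suppose that $\T$ is a countable nice tree on $V$ with distinct cofinal wellfounded branches $b$ and $c$. A \emph{node} is an ordinal below $\lh(\T)$ or one of $b,c$. In this section $\delta$ denotes $\sup_\xi\lambda_\xi$. Fix a regular $\theta>|V_{\delta+\omega_1+\omega}|$, and for each node $\gamma$ let $A_\gamma=i_{0\gamma}(V_\theta)$. The height of $A_\gamma$ is regular in $M_\gamma$.

Let $\LL$ be the logic $L_{\omega_1\omega_1}$, with countable conjunctions and quantifiers over countable sequences. It is always evaluated in $V$, so these sequences need not belong to the structure in question. Every formula has countable quantifier rank. In this section, \emph{definable} means definable by a formula of $\LL$ from countably many parameters.

\subsection{Hulls and amalgams}

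A \emph{part} is a triple $(M,A,\eta)$ such that $M=M_\gamma$ and $A=A_\gamma$ for some node $\gamma$, the ordinal $\eta\leq\delta$ is a limit, and $M$ is $\eta$-covering. Its \emph{interface} is $I=M|\eta$. A \emph{hull} of the part is a set $R=H\cap A$, where
\begin{enumerate}
\item $H\in M$ is a first order elementary substructure of $M|((\Ord\cap A)+\omega)$,
\item $M|(\eta+\omega_1)\cup\{A\}\subseteq H$, and
\item every function from $I$ to $R$ that belongs to $M$ belongs to $R$.
\end{enumerate}
The hull is \emph{small} if its $M$-cardinality is at most that of $M|(\eta+\omega_1+1)$. By the L\"owenheim--Skolem theorem in $M$, every finite subset of $A$ is contained in a small hull. By covering, so is every countable subset. The transitive collapses of small hulls all lie in a single $M|\eta^*$, where $\eta^*$ is a limit ordinal less than every inaccessible of $M$ above $\eta$.

An \emph{amalgam} of countably many parts $(M^k,A^k,\eta^k)$ is the disjoint union of the structures $(A^k,\in)$, with a unary predicate for each of them, and with countably many further binary relations on the disjoint union of the interfaces.

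\begin{lemma}\label{hull}
If some of the parts of an amalgam $\fA$ are replaced by hulls, the result is an $\LL$-elementary substructure of $\fA$.
\end{lemma}
\begin{proof}
Consider one part $(M,A,\eta)$. Let $F\subseteq A$ be the set of functions from $I$ to $A$ that belong to $M$. Given $\vec g=(g_1,\dots,g_n)$ from $F$, let $g_0$ be the identity on $I$. Let $d(\vec g)$ record $n$ and the truth values of
\[g_l(x)\in g_m(y),\qquad g_l(x)=g_m(y)\qquad(l,m\leq n;\ x,y\in I).\]
By recursion on $\zeta<\omega_1$, set
\[t_\zeta(\vec g)=\big(d(\vec g),\ \{(\zeta',t_{\zeta'}(\vec g^\frown h)):\zeta'<\zeta,\ h\in F\}\big).\]
This recursion takes place in $M$, and its values lie in $M|(\eta+\omega_1)$.

\medskip\noindent\textit{Claim.} Suppose that for each part $k$ we are given $\vec g^{\,k}$ and $\vec f^{\,k}$ with $t_\zeta(\vec g^{\,k})=t_\zeta(\vec f^{\,k})$. Then the map $g^k_l(x)\mapsto f^k_l(x)$ preserves truth in $\fA$ of all formulas of quantifier rank at most $\zeta$.
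\medskip

Since the values of $d$ agree, the map is well defined and injective, preserves $\in$, and is the identity on every interface. So it preserves atomic formulas. We continue by induction on formulas, and only the case of $\exists\vec y\,\psi$ needs an argument. Let $\zeta'<\zeta$ be the rank of $\psi$, and let $\vec y$ be a witness. In each part choose $h^k\in F$ whose range contains the entries of $\vec y$ in that part. Then choose $\bar h^k$ with $t_{\zeta'}(\vec g^{\,k\frown}h^k)=t_{\zeta'}(\vec f^{\,k\frown}\bar h^k)$. The extended map carries $\vec y$ to a witness on the other side. The converse is symmetric, so the Claim is proved.

We now verify the Tarski--Vaught criterion. Let $R^k$ be the hull replacing $A^k$, or $A^k$ itself if that part is kept. Suppose $\vec x$ is a countable sequence from the substructure and $\fA\models\psi[\vec x,\vec y]$, where $\psi$ has rank $\zeta$. Cover the entries of $\vec x$ in part $k$ by some $g^k\in F$. As $R^k\in M^k$, we may assume that $g^k$ takes values in $R^k$, and then $g^k\in R^k$. Cover the entries of $\vec y$ in part $k$ by $h^k\in F$. By clauses 1 and 2 in the definition of a hull, there is $\bar h^k\in F\cap R^k$ with $t_\zeta(g^k,\bar h^k)=t_\zeta(g^k,h^k)$. Its range is contained in $R^k$. The map given by the Claim fixes $\vec x$ and sends $\vec y$ into the substructure.
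\end{proof}

We will use hulls to color the elements of a part $(M,A,\eta)$. Given a countable $Y\subseteq A$, fix $g:I\to A$ in $M$ with $Y\subseteq\rge(g)$. In $M$, choose for each $x\in A$ a small hull $R_x$ containing $x$ and $g$. Let
\[\chi_Y(x)=(\bar R_x,\bar x,\bar g)\]
be the transitive collapse of $(R_x,x,g)$. Then $\chi_Y\in M$ and $\chi_Y:A\to M|\eta^*$. If $\chi_Y(x)=\chi_Y(x')$, there is an isomorphism from $R_x$ to $R_{x'}$ that sends $x$ to $x'$ and fixes $g$. It is the identity on the transitive set $I$, and hence on $Y$.

\subsection{Coding a tail of the tree}

Fix $\alpha<\lh(\T)$. For $\beta<\alpha$ choose a limit ordinal $\eta_\beta\in[\nu_\beta,\lambda_\beta)$ above the critical points of all extenders that $\T$ applies to $M_\beta$. This is possible because $\T$ is countable and $\lambda_\beta$ has uncountable cofinality. Let $\eta_\alpha=\nu_\alpha$. Then $(M_\beta,A_\beta,\eta_\beta)$ is a part for each $\beta\leq\alpha$, and its interface $I_\beta$ is contained in $I_\alpha$.

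Let $\fA_\alpha$ be the amalgam of these parts that has, for each $\beta<\alpha$, a relation matching each $x\in I_\beta$ with its copy in $A_\alpha$. The embeddings between the models $M_\beta$ with $\beta\leq\alpha$ are not included in $\fA_\alpha$. Put $J_\xi=I_\xi$ for $\xi<\alpha$, and $J_\xi=M_\xi|\lambda_\xi$ for $\alpha\leq\xi<\lh(\T)$.

\begin{lemma}\label{coding}
For every node $\gamma$ there is a definable set of $\omega$-sequences from $\fA_\alpha$, called \textbf{codes}, and a surjection from this set onto $A_\gamma$. For $\gamma\leq\alpha$, each $x\in A_\gamma$ is coded by the constant sequence with value $x$. The following relations are definable over $\fA_\alpha$ in the codes:
\begin{enumerate}[(a)]
\item membership and equality on $A_\gamma$;
\item the graph of $i_{\xi\gamma}\rest A_\xi$, provided $\xi<_\T\gamma$ and all nodes in $(\xi,\gamma]_\T$ are above $\alpha$;
\item the relation $x=y\in J_\xi$ between $x\in A_\xi$ and $y\in A_\gamma$, provided $\xi<\lh(\T)$ and $\xi,\alpha\leq\gamma$.
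\end{enumerate}
\end{lemma}
\begin{proof}
We use induction on $\gamma$. For $\gamma\leq\alpha$ the assertions hold by the definition of $\fA_\alpha$. The case $\xi=\gamma$ of (c) always follows from (a).

Let $\gamma=\zeta+1>\alpha$, let $\beta$ be its $\T$-predecessor, and let $\mu=\cp(E_\zeta)$. Every element of $A_\gamma$ is $i_{\beta\gamma}(f)(s)$ for some $s\in J_\zeta$ and some $f\in A_\beta$ with domain $M_\beta|\mu$. We code it by interleaving codes for $f$ and $s$. By {\L}o\'s's theorem,
\[i_{\beta\gamma}(f)(s)\in i_{\beta\gamma}(f')(s')\iff\big((s,s'),\ \{(u,u'):f(u)\in f'(u')\}\big)\in E_\zeta,\]
and likewise for equality. The set of pairs on the right is computed in $A_\beta$ and belongs to $J_\beta$, so (c) for $\beta$ and $\zeta$ transfers it to $A_\zeta$. With a code for $E_\zeta$ as a parameter, this gives (a). Constant functions give (b) for $\xi=\beta$. The equation $s=i_{\beta\gamma}(\mathrm{id})(s)$ gives (c) for $\xi=\zeta$. The other cases follow by composition, since $J_\xi\subseteq J_\zeta$ for $\xi\leq\zeta$.

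Let $\gamma>\alpha$ be a limit node. For $\alpha<\zeta<_\T\gamma$ and $x\in A_\zeta$, we code $i_{\zeta\gamma}(x)$ by the countable ordinal $\zeta$, taken in $A_\alpha$, followed by a code for $x$. Then (a) and (b) are countable disjunctions of earlier instances. For (c), fix $\zeta<_\T\gamma$ above $\xi$ and $\alpha$, and note that $i_{\zeta\gamma}$ is the identity on $J_\xi$ by (T2).
\end{proof}

A countable sequence of codes is again a countable sequence. Hence every $\LL$-formula about the sets $A_\gamma$ and the relations (a)--(c) translates into an $\LL$-formula over $\fA_\alpha$.

\subsection{Eliminating quantifiers}

Let $u\in A_\gamma$. A set $P\subseteq u$ is \emph{simple over $A_\gamma$} if there are sets $Y_n\in A_\gamma$ for $n<\omega$ and a set $Z\subseteq\wp(\omega)$ such that
\[P=\{x\in u:\{n:x\in Y_n\}\in Z\}.\]
Equivalently, membership of $x\in u$ in $P$ depends only on which of the $Y_n$ contain $x$. Neither $P$ nor the sequence $(Y_n:n<\omega)$ need belong to $M_\gamma$. Every $Z\subseteq\wp(\omega)$ does belong to $A_\gamma$. Therefore quantification over the simple subsets of $u$ can be expressed in $\LL$.

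\begin{lemma}\label{qe}
For every node $\gamma$ and every $u\in A_\gamma$, each $P\subseteq u$ that is definable over $(A_\gamma,\in)$ is simple over $A_\gamma$.
\end{lemma}
\begin{proof}
We use induction on $\gamma$. If $\gamma=0$ then $P\in A_0$.

Let $\gamma=\alpha+1$, and let $P$ be defined by $\varphi$ from $Y=\{y_n:n<\omega\}$. By Lemma \ref{cover}, $(M_\gamma,A_\gamma,\nu_\alpha)$ is a part. Form its coloring $\chi_Y$ using a function $g$, and write $y_n=g(s_n)$. The colors lie in $M_\gamma|\eta^*=M_\alpha|\eta^*$ for some $\eta^*<\lambda_\alpha$. By Lemma \ref{hull}, applied to this single part, $P=u\cap\chi_Y^{-1}[Q]$, where
\[Q=\{(\bar R,\bar x,\bar g)\in M_\alpha|\eta^*:(\bar R,\in)\models\varphi[\bar x,\bar g(s_0),\bar g(s_1),\dots]\}.\]
The set $Q$ is definable over $A_\alpha$, so it is simple over $A_\alpha$. The witnessing sets may be taken to be subsets of $M_\alpha|\eta^*$, and then they belong to $M_\gamma$. Their preimages under $\chi_Y\rest u$ witness that $P$ is simple over $A_\gamma$.

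Let $\gamma$ be a limit node. Consider any $\alpha<_\T\gamma$ with $u\in\rge(i_{\alpha\gamma})$, and put $P_\alpha=i_{\alpha\gamma}^{-1}[P]$. By Lemma \ref{coding}, $P_\alpha$ is definable over $\fA_\alpha$. For each $\beta<\alpha$, replace $A_\beta$ by a small hull $R_\beta$ containing the parameters that lie in $A_\beta$. By Lemma \ref{hull}, the same formula defines $P_\alpha$ over the resulting substructure.

The collapse $\bar R_\beta$ of $R_\beta$ belongs to $M_\beta|\lambda_\beta\subseteq A_\alpha$. So the substructure has an isomorphic copy with universe
\[(\{\alpha\}\times A_\alpha)\cup\bigcup_{\beta<\alpha}(\{\beta\}\times\bar R_\beta),\]
and this copy is definable over $A_\alpha$ from the countably many parameters $\beta$, $\bar R_\beta$ and $I_\beta$. Thus $P_\alpha$ is definable over $A_\alpha$. By induction it is simple, say with witnesses $Y_{\alpha,n}$.

Any two elements of $u$ lie in $\rge(i_{\alpha\gamma})$ for one such $\alpha$. Hence the countably many sets $i_{\alpha\gamma}(Y_{\alpha,n})$ witness that $P$ is simple.
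\end{proof}

\begin{lemma}\label{otp}
Let $w\in M_c$ be a wellorder of $\delta$, and let $e$ be the isomorphism from $(\delta,w)$ onto an ordinal. Then $e$ is simple over $A_b$.
\end{lemma}
\begin{proof}
We have $M_b|\delta=M_c|\delta$. So $w$ is a countable union of elements of $A_b$, and is therefore definable over $A_b$. Also $e\subseteq\delta\times(\delta^+)^V\in A_b$. Let $e_x$ be the restriction of $e$ to the $w$-predecessors of $x$, and let
\[P=\{(x,e(x)):e_x\text{ is simple over }A_b\}.\]
Then $(x,\xi)\in P$ if and only if some simple set is an isomorphism from the $w$-predecessors of $x$ onto $\xi$. So $P$ is definable over $A_b$.

Suppose $x$ is the $w$-least point outside the domain of $P$. Then $e_x$ is the restriction of $P$ to the $w$-predecessors of $x$. It is definable, hence simple by Lemma \ref{qe}, contrary to the choice of $x$. So $P=e$, and Lemma \ref{qe} applies to $e$.
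\end{proof}

\subsection{The proof of Proposition \ref{unique}}

Let $\rho=(\delta^+)^{M_c}$. In $M_c$ the set $M_c|\delta$ has cardinality $\delta$, so $\rho$ has uncountable cofinality in $V$ by Lemma \ref{cover}. Since the branches are countable, $\rge(i_{\alpha c})\cap\rho$ is cofinal in $\rho$ for all large $\alpha\in c$, and $\rge(i_{\beta b})\cap\rho$ is cofinal in $\rho$ for all large $\beta\in b$.

Choose a successor ordinal $\alpha\in c\setminus b$, and let $\beta=\max(b\cap\alpha)$. Take $\alpha$ so large that both ranges are cofinal in $\rho$ and that $\delta=i_{\alpha c}(\bar\delta)$ for some $\bar\delta$. Let $\bar\rho=(\bar\delta^+)^{M_\alpha}$. By (T2),
\begin{equation}\label{above}
\nu_\alpha<\cp(i_{\alpha c})\leq\bar\delta<\bar\rho.
\end{equation}

For a wellorder $w\in M_\alpha$ of $\bar\delta$ and an ordinal $\xi\in A_\beta$, let $C(w,\xi)$ say that the order type of $i_{\alpha c}(w)$ is less than $i_{\beta b}(\xi)$.

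\medskip\noindent\textit{Claim.} $C$ is definable over $\fA_\alpha$.
\medskip

All nodes of $b$ after $\beta$ are above $\alpha$, so Lemma \ref{coding}(b) applies both to $i_{\beta b}$ and to $i_{\alpha c}$. The identification of the ordinals below $\delta$ in $A_b$ with those in $A_c$ is a countable union of compositions of relations from Lemma \ref{coding}(c). By Lemma \ref{otp}, $C(w,\xi)$ holds if and only if some set that is simple over $A_b$ is an isomorphism from $(\delta,i_{\alpha c}(w))$ onto an ordinal less than $i_{\beta b}(\xi)$. This proves the Claim.

Let $Y$ be the set of those parameters in the definition of $C$ that lie in $A_\alpha$. Form the coloring $\chi_Y$ of the part $(M_\alpha,A_\alpha,\nu_\alpha)$. Suppose $\chi_Y(w)=\chi_Y(w')$. The isomorphism from $R_w$ to $R_{w'}$ fixes $I_\alpha\cup Y$ pointwise. Extend it by the identity on the other parts. By Lemma \ref{hull} the result is an isomorphism between $\LL$-elementary substructures of $\fA_\alpha$, and it fixes all the parameters. Therefore
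\begin{equation}\label{same}
C(w,\xi)\iff C(w',\xi)\qquad\text{for all ordinals }\xi\in A_\beta.
\end{equation}

By (\ref{above}), $M_\alpha$ has an inaccessible cardinal between $\nu_\alpha$ and $\bar\rho$. So in $M_\alpha$ there are fewer than $\bar\rho$ colors. As $\bar\rho$ is regular there, the wellorders of some one color have order types unbounded in $\bar\rho$. Pick $w$ of this color. Pick $\xi$ such that $C(w,\xi)$ holds and $i_{\beta b}(\xi)<\rho$. Since $i_{\alpha c}[\bar\rho]$ is cofinal in $\rho$, there is $w'$ of the same color for which $C(w',\xi)$ fails. This contradicts (\ref{same}).\qed

\section{A strategy for a countable hull}\label{sec:iter}

\subsection{Existence of wellfounded branches}\label{sec:exist}

The next lemma makes illfoundedness continuous, in the sense of \cite{IT}. Let $\T$ be a countable nice tree on $V$ of limit length, let $\beta<\lh(\T)$, and let $(\ell_n:n<\omega)$ be increasing and cofinal in $\lh(\T)$. Let $K$ be the tree of sequences $p=(\alpha_0,\dots,\alpha_n)$ such that $\beta=\alpha_0<_\T\dots<_\T\alpha_n$ and $\alpha_l\geq\ell_l$ for $0<l\leq n$.

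\begin{lemma}\label{continuous}
Suppose that every cofinal branch of $\T$ through $\beta$ is illfounded. Then there are ordinals $\xi_p$ for $p\in K$ such that $\xi_{p^\frown\alpha}<i_{\max(p),\alpha}(\xi_p)$ whenever $p^\frown\alpha\in K$.
\end{lemma}
\begin{proof}
The set $[K]$ of infinite paths through $K$ has small rank, so all the embeddings fix it and its subsets.

We first show, by induction on $\gamma$, that every function $h$ from a subset of $[K]$ into $M_\gamma$ is a countable union of elements of $M_\gamma$. At a limit $\gamma$, split the domain according to a node $\xi<_\T\gamma$ with $h(x)\in\rge(i_{\xi\gamma})$, and apply the induction hypothesis to the preimages. Let $\gamma=\zeta+1$ have predecessor $\xi$, and write $h(x)=i_{\xi\gamma}(f_x)(s_x)$. Split the domain into countably many pieces, on each of which $x\mapsto f_x$ belongs to $M_\xi$ and $x\mapsto s_x$ belongs to $M_\zeta$. The second map then lies in $M_\zeta|\lambda_\zeta\subseteq M_\gamma$. So the restriction of $h$ to each piece is in $M_\gamma$.

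Each $x\in[K]$ determines an illfounded branch. Choose ordinals $\eta^x_n$ and an infinite $Z_x\subseteq\omega$ such that $i_{x(n),x(n+1)}(\eta^x_n)\geq\eta^x_{n+1}$ for all $n$, with strict inequality for $n\in Z_x$. Let $\Omega$ exceed all the $\eta^x_n$. For $p\in K$ of length $n+1$, let $h_p(x)=\eta^x_n$ for $x\in[K]$ extending $p$. Write the domain of $h_p$ as an increasing union of sets $D_{p,k}$ with $h_p\rest D_{p,k}\in M_{\max(p)}$.

Let $S$ consist of the tuples $(p,g_0,\dots,g_n)$ such that
\begin{enumerate}
\item $p\in K$ has length $n+1$ and $g_l:D_{p\rest(l+1),n}\to\Omega$, and
\item $g_l(x)\geq g_{l+1}(x)$ whenever both are defined, with strict inequality if $l\in Z_x$.
\end{enumerate}
Order $S$ by extension in each coordinate. An infinite chain of proper extensions would give some $x\in[K]$ and ordinals $g_l(x)$, for $l<\omega$, that never increase and decrease infinitely often. So $S$ is wellfounded.

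For $p=(\alpha_0,\dots,\alpha_n)\in K$, let $s_p=(p,g_0,\dots,g_n)$, where
\[g_l=i_{\alpha_l\alpha_n}\big(h_{p\rest(l+1)}\rest D_{p\rest(l+1),n}\big).\]
The embeddings fix all parameters in the definition of $S$ other than $\Omega$, so $s_p\in i_{0\alpha_n}(S)$. Moreover $s_{p^\frown\alpha}$ properly extends $i_{\alpha_n\alpha}(s_p)$. Let $\xi_p$ be the rank of $s_p$ in $i_{0\alpha_n}(S)$.
\end{proof}

\begin{corollary}\label{nonew}
Let $P$ be a transitive model of a large enough fragment of $\ZFC$. Suppose $P\models$ ``$\,\U$ is a countable nice tree on $V$ of limit length''. Then every cofinal wellfounded branch of $\U$ belongs to $P$, and so there is at most one.
\end{corollary}
\begin{proof}
By Proposition \ref{unique}, $P$ contains at most one such branch. If $d\notin P$ is a cofinal branch, we can therefore choose $\beta\in d$ such that every cofinal branch through $\beta$ in $P$ is illfounded. Apply Lemma \ref{continuous} in $P$. The ordinals $\xi_p$ along a path through $K$ contained in $d$ show that $d$ is illfounded.
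\end{proof}

We use the following theorem of Martin and Steel \cite[Theorems 3.12 and 4.3]{IT}. Let $P$ be the transitive collapse of a countable elementary substructure of a sufficiently closed $V_\eta$, and let $\U$ be a countable putative plus two tree on $P$. Then either $\U$ has a wellfounded last model, or it has a wellfounded \emph{maximal} branch. The latter is a cofinal branch of $\U\rest\ell$, for some limit $\ell\leq\lh(\U)$, that differs from $[0,\ell)_\U$ if $\ell<\lh(\U)$.

\begin{proof}[Proof of Theorem \ref{iterability}]
The tree $\T$ is plus two, because the critical points below $\lambda_\alpha$ are bounded in $\lambda_\alpha$ by Lemma \ref{cover}. Take a countable substructure containing $\T$ of a sufficiently elementary $V_\eta$. Let $P$ be its collapse and $\U$ the image of $\T$. By Corollary \ref{nonew}, any wellfounded maximal branch of $\U$ is cofinal in $\U$ and belongs to $P$. So by the theorem of Martin and Steel, $P$ sees either a wellfounded last model or a cofinal wellfounded branch of $\U$. Elementarity gives the same for $\T$. Uniqueness is Proposition \ref{unique}.
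\end{proof}

\subsection{The strategy is universally Baire}\label{sec:strategy}

From here through Section \ref{sec:real} we assume that there is a proper class of Woodin cardinals. A set of reals is \emph{$\kappa$-universally Baire} if it is the projection of a tree $T$ for which there is a tree $U$ such that $T$ and $U$ project to complements after any forcing of size less than $\kappa$. We use the following facts from \cite{FMW,Larson,DMT}.
\begin{enumerate}[(U1)]
\item Every set projective in a universally Baire set is universally Baire. If $Y\in\Gamma^\infty$ then $L(Y,\bR)\models\AD^+$.
\item The set $\{x:\varphi(x,z)\}$ is $\kappa$-universally Baire provided that club many countable substructures of a sufficiently elementary $V_\eta$ are \emph{generically correct}. This means the following. Let $P$, $\bar z$, $\bar\kappa$ be the collapses of the substructure, of $z$ and of $\kappa$, and let $g\in V$ be $P$-generic for a poset of size less than $\bar\kappa$. Then for all reals $x\in P[g]$, $P[g]\models\varphi(x,\bar z)$ if and only if $\varphi(x,z)$ holds.
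\end{enumerate}

By Replacement we may fix $\kappa$ such that every $\kappa$-universally Baire set is universally Baire. From now on $\delta$ is an arbitrary Woodin cardinal above $\kappa$; this is what ``sufficiently large'' means in Theorem \ref{main}. Fix a wellorder $\lhd$ of $V_\delta$, an inaccessible $\theta>\delta$, and an elementary embedding
\begin{center}
$\pi:N\to V_\theta$
\end{center}
with $N$ countable and transitive and $\kappa,\delta,\lhd\in\rge(\pi)$. Let $\mathcal E$ be the set of nice extenders in $V_\delta$ with critical point above $\kappa$. All trees on $N$ are understood to be nice and to use extenders from the images of $\pi^{-1}(\mathcal E)$. The copy $\pi\T$ of such a tree on $V_\theta$ is again nice.

Let $\Sigma$ be the set of countable trees $\T$ on $N$ such that all models of $\pi\T$ are wellfounded. By Theorem \ref{iterability}, applied in $V_\theta$, the set $\Sigma$ is closed under one-step extensions, and each $\T\in\Sigma$ of limit length has exactly one extension in $\Sigma$ by a cofinal branch.

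Suppose $g$ is generic for a poset smaller than all critical points of a nice tree. By the L\'evy--Solovay argument, the tree lifts to a nice tree with models $M_\alpha[g]$, whose embeddings act on the ordinals as before. In particular the two trees have the same wellfounded branches. This applies also to trees on the ground model that lie in the extension.

\begin{proposition}\label{ub}
The set of reals coding elements of $\Sigma$ is universally Baire.
\end{proposition}
\begin{proof}
We check (U2) for the definition of $\Sigma$. Let $k:P\to V_\eta$ be the uncollapse map of a countable substructure containing the parameters, let $Q=k^{-1}(V_\theta)$, and let $\bar\pi=k^{-1}(\pi)$. Then $\pi=k\circ\bar\pi$. Let $g$ be as in (U2), and let $\T$ be a tree on $N$ that is countable in $P[g]$. We must show that the models of $\bar\pi\T$ are wellfounded if and only if those of $\pi\T$ are. The models of $\bar\pi\T$ embed into those of $\pi\T$, which gives one direction.

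Suppose the models of $\bar\pi\T$ are wellfounded. We show by induction that those of $\pi\T$ are. Successor steps are given by Theorem \ref{iterability}. At a limit $\ell<\lh(\T)$, let $d$ be the cofinal wellfounded branch of $\pi\T\rest\ell$. Then $d$ is a wellfounded branch of $\bar\pi\T\rest\ell$, and so of its lift to $Q[g]$. The same holds for $[0,\ell)_\T$. By Corollary \ref{nonew}, applied to $Q[g]$, we get $d=[0,\ell)_\T$.
\end{proof}

\section{Making a countable set generic}

We recall Woodin's extender algebra (see \cite[Section 7.2]{Outline}). Consider the infinitary propositional formulas in $V_\delta$ about a real. Let $E\in\mathcal E$ have critical point $\mu$ and length $\lambda$. The \emph{axioms of $E$} are the formulas
\[i_E(\vec\varphi)_\mu\rightarrow\bigvee_{\xi<\mu}\varphi_\xi,\]
where $\vec\varphi=(\varphi_\xi:\xi<\mu)$ is a sequence of formulas in $V_\mu$ and $i_E(\vec\varphi)_\mu\in V_\lambda$. The extenders in $\mathcal E$ witness that $\delta$ is Woodin, so the Lindenbaum algebra of these axioms is $\delta$-cc. Woodin's theorem is that a real satisfying all the axioms of a transitive model is generic over that model for its version of this algebra.

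\begin{lemma}\label{generic}
To each nonempty countable transitive set $a$ one can assign the last model $N_a$ of a tree in $\Sigma$, a countable ordinal $\gamma_a$ and a map $F_a$ so that:
\begin{enumerate}
\item $a$ belongs to a generic extension of $N_a$ by its extender algebra;
\item $F_a$ maps $\gamma_a\times a^{<\omega}$ onto $N_a(a)$;
\item the assignment is first order definable with parameters over $(HC,\in,\Sigma)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Give $a^\omega$ the product of the discrete topologies. For $e\in a^\omega$ let $x_e=\{(m,n):e(m)\in e(n)\}$. For comeager many $e$, the map $e$ is onto $a$, and then $a$ can be recovered from $x_e$. Call an extender of an iterate of $N$ \emph{bad} if one of its axioms fails of $x_e$ for nonmeager many $e$.

We build a tree $\T$ with models $N_\alpha$, following $\Sigma$ at limit stages. If $N_\alpha$ has no bad extender in its image of $\pi^{-1}(\mathcal E)$, we stop and set $N_a=N_\alpha$. Otherwise let $\lambda_\alpha$ be the least length of one. Among the bad extenders $E$ of that length, keep those minimizing $(\lambda_\alpha^+)^{\Ult(N_\alpha,E)}$. Let $E_\alpha$ be the first of these in the image of $\pi^{-1}(\lhd)$.

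\medskip\noindent\textit{Claim 1.} The lengths $\lambda_\alpha$ are strictly increasing.
\medskip

Suppose the tree has been built up to $N_\alpha$, that $\xi<\alpha$, and that $E\in N_\alpha$ is bad and has length at most $\lambda_\xi$. By (T1), $E\in\Ult(N_\xi,E_\xi)\subseteq N_\xi$. Given that its length is inaccessible, the niceness of $E$ and the set of its axioms are determined by $(N_\xi|\lambda_\xi,E)$. So $E$ is a bad extender of $N_\xi$, and its length must be $\lambda_\xi$. From $E$ and $N_\xi|\lambda_\xi$ one can list the subsets of $\lambda_\xi$ in $\Ult(N_\xi,E)$ in order type $\lambda_\xi$. Hence $(\lambda_\xi^+)^{\Ult(N_\xi,E)}<(\lambda_\xi^+)^{\Ult(N_\xi,E_\xi)}$, contrary to the choice of $E_\xi$.

\medskip\noindent\textit{Claim 2.} The construction stops at a countable stage.
\medskip

Suppose $\T$ reaches length $\omega_1$. By Theorem \ref{iterability}, applied after forcing with $\Coll(\omega,\omega_1)$, the tree $\pi\T$ has a unique cofinal wellfounded branch $b$ in the extension. By homogeneity $b\in V$.

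Let $X$ be a countable elementary substructure of a large $V_\eta$ with $\T,b,a\in X$. Let $k$ be its uncollapse map and $\alpha=X\cap\omega_1$. As usual, $\alpha\in b$ and $k\rest N_\alpha=i_{\alpha b}$. Let $\zeta+1$ be the successor of $\alpha$ in $b$, so that $\cp(E_\zeta)=\alpha$. Let $\vec\varphi$ give an axiom witnessing that $E_\zeta$ is bad, and put $\psi=i_{E_\zeta}(\vec\varphi)_\alpha$. By (T1), $\vec\varphi\in N_\alpha$. The map $i_{\zeta+1,b}$ fixes $\alpha$ and $\psi$, so $\psi=k(\vec\varphi)_\alpha$.

Countable formulas define Borel sets. So there is a basic open set $O\subseteq a^\omega$ such that, for comeager many $e\in O$, the real $x_e$ satisfies $\psi$ and satisfies no $\varphi_\xi$. Since $O$ and $k(\vec\varphi)$ belong to $X$, there is $\xi\in X\cap\omega_1$ such that $x_e$ satisfies $k(\vec\varphi)_\xi$ for comeager many $e\in O$. But $k(\vec\varphi)_\xi=\varphi_\xi$, a contradiction.
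\medskip

The model $N_a$ has countably many axioms, so comeager many $x_e$ satisfy all of them. This gives clause 1.

Fix an enumeration of $N$ once and for all, and let $i:N\to N_a$ be the iteration map. By (T3), this enumeration and $i(\pi^{-1}(\lhd))$ determine a wellorder of $N_a$. The model $N_a(a)$ is the union of the sets $L_\xi(N_a|\xi,a)$ for $\xi\in\Ord\cap N_a$. So the wellorder and the usual enumeration of definitions give a surjection $F_a$ as in clause 2. At no point did we choose an enumeration of $a$, and clause 3 follows.
\end{proof}

\section{The club quantifier}

The lemma of this section is an application of Woodin's stationary tower and is presumably folklore. Let $\mathbb Q_{<\gamma}$ be the countable tower at a Woodin cardinal $\gamma$. A generic $G$ for it gives an embedding $j:V\to M$ with $j(\omega_1)=\gamma$, where $M$ is closed under countable sequences in $V[G]$. We use two results of Woodin.
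\begin{enumerate}
\item[(U3)] (Tree Production Lemma, \cite[Section 4]{DMT}.) Suppose that the truth of $\varphi(x,z)$, for reals $x$, is absolute between successive generic extensions by posets of size at most $\gamma$. Suppose also that for $G$, $j$ and $M$ as above and all reals $x\in V[G]$, we have $M\models\varphi(x,j(z))$ if and only if $V[G]\models\varphi(x,z)$. Then $\{x:\varphi(x,z)\}$ is $\gamma$-universally Baire.
\item[(U4)] (\cite[Sections 2.7 and 3.1]{Larson}.) Let $\gamma_0<\gamma_1<\cdots$ be Woodin cardinals with supremum $\lambda<\gamma$. Some condition in $\mathbb Q_{<\gamma}$ forces that each $G_n=G\cap V_{\gamma_n}$ is generic for $\mathbb Q_{<\gamma_n}$. In that case $j$ factors through the embedding given by each $G_n$, and $\bigcup_n\bR^{V[G_n]}$ is the set of reals of a symmetric extension of $V$ by $\Coll(\omega,{<}\lambda)$.
\end{enumerate}

\begin{lemma}\label{club}
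Let $\mathcal S\subseteq\bR\times\wp_{\omega_1}(\bR)$. Suppose that the set of pairs $(x,y)$ such that $y$ codes an enumeration of some $\sigma$ with $(x,\sigma)\in\mathcal S$ is universally Baire. Then each section $\mathcal S_x$ contains a club or is disjoint from a club, and $\{x:\mathcal S_x\text{ contains a club}\}$ is universally Baire.
\end{lemma}
\begin{proof}
The code set has a canonical interpretation in every generic extension, given by complementing trees $T$ and $U$. By absoluteness of wellfoundedness, it remains invariant under changes of enumeration. So $\mathcal S$ has a canonical interpretation as well.

Let $W$ be a generic extension of $V$ and let $x\in W$. Let $\varphi(x)$ be the statement that $\Coll(\omega,\bR^W)$ forces $(x,\bR^W)\in\mathcal S$. If $\varphi(x)$ fails, the opposite is forced, by homogeneity. Suppose $\varphi(x)$ holds, and let $X$ be a countable elementary substructure of a large rank of $W$ containing $x$, $T$ and $U$. A generic over the collapse of $X$ gives an enumeration of $X\cap\bR$ together with a branch through the collapse of $T$. This branch lifts to $T$, so $X\cap\bR\in\mathcal S_x$. Thus $\mathcal S_x$ contains a club. In the same way, if $\varphi(x)$ fails then $\mathcal S_x$ is disjoint from a club. This proves the first assertion.

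For the second we check the hypotheses of (U3) at an arbitrary Woodin cardinal, with sufficiently complementing $T$ and $U$ as the parameter. Let $j:V\to M\subseteq V[G]$ be a tower embedding. The projections of $j(T)$ and $j(U)$ are disjoint and contain those of $T$ and $U$, so $M$ and $V[G]$ interpret $\mathcal S$ in the same way. Every club of $M$ in $\wp_{\omega_1}(\bR)$ is a club of $V[G]$. By the previous paragraph, applied in both models, they agree about $\varphi$.

It remains to show that $W$ and a generic extension $W[h]$ agree about $\varphi(x)$ for $x\in W$. Choose $\gamma_n$, $\lambda$ and $\gamma$ as in (U4), above the size of the forcing for $h$. Apply (U4) over $W$, and let $\bR^*=\bigcup_n\bR^{W[G_n]}$. Suppose $W\models\varphi(x)$. Fix $f:\bR^{<\omega}\to\bR$ in $W$ such that every countable set closed under $f$ is in $\mathcal S_x$. Each $\bR^{W[G_n]}$ is the set of reals of a model through which $j$ factors, so it is closed under $j(f)$. Hence so is $\bR^*$, which is countable in $M$. Therefore $(x,\bR^*)\in\mathcal S$. Likewise, if $W\models\neg\varphi(x)$ then $(x,\bR^*)\notin\mathcal S$.

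By homogeneity, it follows that $W\models\varphi(x)$ if and only if $(x,\bR^*)\in\mathcal S$, whenever $\bR^*$ is the set of reals of a symmetric extension of $W$ by $\Coll(\omega,{<}\lambda)$. The same holds for $W[h]$. Every such symmetric extension of $W[h]$ is also one of $W$, so the two models agree.
\end{proof}

\section{Putting the pieces together}

We first show that $M(a)$ depends only locally on $M$. The lemma is proved in $\ZF$. Note that every element of $M(a)$ has the form $\tau(u,a,z)$ with $u\in M$ and $z\in a^{<\omega}$. Here $\tau$ is the absolute operation that evaluates a definition over a level $L_\xi(M|\xi,a)$, and $u$ specifies $M|\xi$, the formula and the parameters from $M$.

\begin{lemma}[$\ZF$]\label{local}
Let $M\subseteq V$ be a transitive set or class model of $\ZF$ with $V_{\delta+\omega}\subseteq M$. Let $G\subseteq\Coll(\omega,\delta)$ be $V$-generic and let $a\in M[G]$ be transitive. Then $V(a)\cap M[G]=M(a)$.
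\end{lemma}
\begin{proof}
Clearly $M(a)\subseteq V(a)\cap M[G]$. Let $Y\in V(a)\cap M[G]$. By induction on rank we may assume $Y\subseteq M(a)|\xi$, where $\xi\in M$. Write $Y=\tau(u,a,z)$ with $u\in V$. Choose names $\dot Y,\dot a,\dot z\in M$ for $Y,a,z$, and choose $p\in G$ forcing over $V$ that $\dot Y=\tau(\check u,\dot a,\dot z)$.

Call a filter $G'$ \emph{suitable} if it is $M$-generic, contains $p$, and interprets $\dot a$ and $\dot z$ as $a$ and $z$. A suitable filter is $V$-generic, so it interprets $\dot Y$ as $Y$.

Let $\mathbb C\in M(a)$ collapse to $\omega$ a rank initial segment of $M(a)$ containing $V_{\delta+\omega}$, $a$ and the three names. If $h\subseteq\mathbb C$ is $V[G]$-generic, then the existence of a suitable filter is a $\Sigma^1_1$ statement about a real of $M(a)[h]$. It holds in $V[G][h]$, and so in $M(a)[h]$. Therefore $Y$ is the set of $y\in M(a)|\xi$ such that some condition in $\mathbb C$ forces over $M(a)$ that $y\in\dot Y^{G'}$ for some suitable $G'$. Thus $Y\in M(a)$.
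\end{proof}

\subsection{The proof of Theorem \ref{main}}

We keep the notation of Section \ref{sec:strategy}. Club many $\sigma\in\wp_{\omega_1}(\bR)$ include $V_\omega$ and are therefore transitive. We consider only such $\sigma$.

\begin{lemma}\label{transfer}
Let $\varphi$ be a first order sentence that holds in $(\bR,\in,Y)$ for all $Y\in\Gamma^\infty$. Then for club many $\sigma$, it holds in $(\sigma,\in,Y)$ for all $Y\in\wp(\sigma)\cap N_\sigma(\sigma)$.
\end{lemma}
\begin{proof}
Suppose not. By pressing down, there is $z\in\bR^{<\omega}$ such that the set $S$ of those $\sigma$ for which some $F_\sigma(\xi,z)$ is a counterexample is stationary. For $\sigma\in S$ let $Y_\sigma$ be the counterexample with least $\xi$. For other $\sigma$ let $Y_\sigma=\emptyset$.

The relation ``$x\in Y_\sigma$'' is definable over $(HC,\in,\Sigma)$. By Proposition \ref{ub} and (U1), Lemma \ref{club} applies to it. So the set
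\[Y=\{x:x\in Y_\sigma\text{ for club many }\sigma\}\]
is universally Baire, and each $x\notin Y$ lies outside $Y_\sigma$ for club many $\sigma$. Taking a diagonal intersection, we get $Y_\sigma=Y\cap\sigma$ for club many $\sigma$. Choose such a $\sigma$ in $S$ with $(\sigma,\in,Y\cap\sigma)\prec(\bR,\in,Y)$. Then $\varphi$ fails in $(\bR,\in,Y)$, a contradiction.
\end{proof}

We apply the lemma to the following sentences.
\begin{enumerate}[(i)]
\item There is a real equal to $Y\cap V_\omega$.
\item The game on $\omega$ with payoff $Y\cap\omega^\omega$ is determined.
\item If $Y$ codes a nonempty tree on $\bR$ with no terminal nodes, then some real codes an infinite branch through it.
\item $Y$ does not code a sharp $(Z,\bR)^\#$ that contains the sentence $\neg\AD^+$.
\end{enumerate}
For (iv), recall that being such a sharp is first order over $(\bR,\in,Y)$, because the wellfoundedness condition only concerns countable substructures (see \cite{Solovay}). By (U1), all four sentences hold for every $Y\in\Gamma^\infty$.

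Fix one $\sigma$ in the four resulting clubs. By Lemma \ref{generic}, $N_\sigma$ satisfies the following statement about its version of $\delta$:
\begin{quote}
some forcing of size at most $\delta$ adds a set of reals $\sigma\supseteq V_\omega$ such that (i)--(iv) hold in $(\sigma,\in,Y)$ for all $Y\in\wp(\sigma)\cap V(\sigma)$.
\end{quote}
By elementarity, this statement holds in $N$ and hence in $V_\theta$. Any forcing of size at most $\delta$ is absorbed by $\Coll(\omega,\delta)$. So if $G\subseteq\Coll(\omega,\delta)$ is $V$-generic, there is $\sigma\in V_\theta[G]$ such that (i)--(iv) hold for all subsets of $\sigma$ in $V_\theta(\sigma)$. By Lemma \ref{local}, these are all the subsets of $\sigma$ in $V(\sigma)$.

By (i), $\sigma=\bR^{V(\sigma)}$. By (ii) and (iii), $V(\sigma)$ satisfies $\AD$ and $\DC_\bR$. Since $V\models\ZFC$, every nonempty set in $V(\sigma)$ is there a surjective image of $\xi\times\sigma$ for some ordinal $\xi$. So $\DC$ follows from $\DC_\bR$, by always choosing the least available ordinal.

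Finally, let $Z\in\wp(\sigma)\cap V(\sigma)$. The sharp $(Z,\sigma)^\#$ exists in $V[G]$. It is computed from $L(Z,\sigma)$ and any $\omega$-sequence of large enough cardinals, so it belongs to $V(\sigma)$. By (iv), $L(Z,\sigma)\models\AD^+$. A model of $\AD$ satisfies $\AD^+$ exactly when all its inner models $L(Z,\bR)$ do (see \cite{LarsonAD}). Hence $V(\sigma)\models\AD^+$.\qed

\subsection{The proof of Theorem \ref{mainreal}}\label{sec:real}

Let $\mu_\alpha$ be the club filter on $\wp_{\omega_1}(\alpha^\omega)$, and let
\begin{center}
$\mathcal C^+=L(\Gamma^\infty,\Ord^\omega)[(\mu_\alpha:\alpha\in\Ord)]$.
\end{center}
Under the hypotheses of Theorem \ref{mainreal}, Koschat \cite[Theorem 5.3]{Koschat} proved that each $\mu_\alpha$ restricts to an ultrafilter of $\mathcal C^+$ and that $\wp(\bR)\cap\mathcal C^+=\Gamma^\infty$. This result takes the place of Lemma \ref{club}.

In particular $\wp(\bR)\cap L(\Gamma^\infty,\bR)=\Gamma^\infty$, which implies that $L(\Gamma^\infty,\bR)\models\AD_\bR$ (see the proof of \cite[Proposition 4.1]{ST}). Under $\AD_\bR$, every set of reals is determined by a countable system of measures on ordinals below $\Theta$ \cite{MW}, and such measures are ordinal definable by a theorem of Kunen. So $\mathcal C^+$ contains a surjection from some $\alpha^\omega$ onto $\Gamma^\infty$. It follows that the club filter on $\wp_{\omega_1}(\Gamma^\infty)$ also restricts to an ultrafilter of $\mathcal C^+$, and that this ultrafilter belongs to $\mathcal C^+$.

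With our convention about reals, $\bR\subseteq\Gamma^\infty$ and $\Gamma^\infty$ is transitive. For countable $X\prec(\Gamma^\infty,\in)$, let $a_X$ be the transitive collapse of $X$.

\medskip\noindent\textit{Claim.} Let $\varphi$ hold in $(\Gamma^\infty,\in,Y)$ for all $Y\in\wp(\Gamma^\infty)\cap\mathcal C^+$. Then for club many $X$, it holds in $(a_X,\in,Y)$ for all $Y\in\wp(a_X)\cap N_{a_X}(a_X)$.
\medskip

Suppose not. Press down to fix $z\in(\Gamma^\infty)^{<\omega}$ such that, for stationarily many $X$, some $F_{a_X}(\xi,\bar z)$ is a counterexample, where $\bar z$ is the collapse of $z$. Let $Y_X\subseteq X$ be the preimage under the collapse of the counterexample with least $\xi$, and let $Y_X=\emptyset$ if there is none. By Proposition \ref{ub}, the map $X\mapsto Y_X$ belongs to $\mathcal C^+$. Hence so does $Y=\{B:B\in Y_X\text{ for club many }X\}$. We have $Y_X=Y\cap X$ for club many $X$, and we reach a contradiction as in Lemma \ref{transfer}. This proves the Claim.

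Apply the Claim to the following three sentences.
\begin{enumerate}
\item There is an element equal to $Y\cap\bR$.
\item Every game on reals whose payoff is coded by an element has a winning strategy coded by an element.
\item If $Y$ codes a nonempty tree with no terminal nodes, then some element codes an infinite branch through it.
\end{enumerate}
The third is true because $\Gamma^\infty$ is closed under countable joins. As in the proof of Theorem \ref{main}, we obtain a transitive $a\in V[G]$ such that the three sentences hold for all subsets of $a$ in $V(a)$. The first gives $a=V(a)|(\omega+2)$. The second then gives $\AD_\bR$, and the third gives $\DC$.\qed

\subsection{The proofs of the corollaries}

Let $M$ and $M'$ be as in Lemma \ref{local}, and let $j:M\to M'$ be elementary with $\cp(j)>\delta$. Let $a\in M[G]$ be transitive and of rank at most $\omega+2$. The lift of $j$ to $M[G]$ fixes $a$, so it restricts to an elementary embedding
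\begin{center}
$j^+:M(a)\to M'(a)$, \quad $j^+(\tau(u,a,z))=\tau(j(u),a,z)$.
\end{center}
By this formula, the restriction of $j^+$ to any set in $M(a)$ is computed from $a$ and a set-sized restriction of $j$. So it belongs to $V(a)$. If $M$ is a set, then $j^+$ itself belongs to $V(a)$.

\begin{proof}[Proof of Corollary \ref{consistency}]
For clause 1, a proper class of extendible cardinals gives the hypotheses of Theorem \ref{mainreal}. Let $V(a)$ be the resulting model, and let $\mu>\delta$ be extendible in $V$. For each inaccessible $\eta>\mu$ there are an inaccessible $\eta'$ and an elementary $j:V_\eta\to V_{\eta'}$ with $\cp(j)=\mu$ and $j(\mu)>\eta$. By Lemma \ref{local}, $V_\eta(a)=V(a)|\eta$ and $V_{\eta'}(a)=V(a)|\eta'$. So the maps $j^+$ witness that $\mu$ is extendible in $V(a)$.

For clause 3, work in a model of $\ZF$ with a Reinhardt embedding $j:V\to V$ whose critical point $\kappa$ satisfies $V_\kappa\models\ZFC$. The usual reflection arguments show that $V_\kappa$ has a proper class of Woodin cardinals. Apply Theorem \ref{main} in $V_\kappa$ to obtain $\delta<\kappa$ and $\sigma$. By Lemma \ref{local}, $V_\kappa(\sigma)=V(\sigma)|\kappa$. As $\AD^+$ depends only on $\wp(\bR)$, it holds in $V(\sigma)$. The embedding $j^+:V(\sigma)\to V(\sigma)$ is amenable to $V(\sigma)$ and is definable in $(V[G],V,j)$. So $V(\sigma)$ satisfies $\ZF$ in the language with $j^+$, and $\kappa$ is Reinhardt there.

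For clause 2 we use a theorem of Schlutzenberg \cite{Schlutzenberg}. From $\ZFC+I_0$ he obtains a model of $\ZF$ in which $V_\lambda\models\ZFC$, there is an elementary $j:L(V_{\lambda+1})\to L(V_{\lambda+1})$ with critical point $\kappa<\lambda$, and $V_{\lambda+2}\subseteq L(V_{\lambda+1})$. Work in this model and let $M=L(V_{\lambda+1})$. As in clause 3, there are $\delta<\kappa$ and $\sigma$ with $V(\sigma)\models\AD^+$. Each element of $V[G]|(\lambda+2)$ has a name coded in $V_{\lambda+2}$, and so belongs to $M[G]$. By Lemma \ref{local}, $V(\sigma)|(\lambda+2)=M(\sigma)|(\lambda+2)$. The restriction of $j^+$ to this set is the required embedding.
\end{proof}

\begin{proof}[Proof of Corollary \ref{forcing}]
Let $W=V(\sigma)$ be as in Theorem \ref{main}, and let $H\subseteq\Pmax^W$ be $V[G]$-generic. By Woodin's analysis of $\Pmax$ under $\AD^{L(\bR)}$ \cite[Chapter 4]{WoodinBook}, this forcing is $\omega$-closed and homogeneous in $W$, and $L(\sigma)[H]$ contains a wellorder of $\sigma$. So $W[H]$ has the same reals as $W$ and satisfies $\ZFC$. It lies between $V$ and $V[G][H]$, and is therefore a set generic extension of $V$.

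By homogeneity, every set of reals that is ordinal definable in $W[H]$ from a real belongs to $W$, and so is determined. Let $\Gamma=\wp(\sigma)\cap W$. Then $L(\Gamma,\sigma)\models\AD^+$. Every set of reals in $W[H]$ has a name coded by an element of $\Gamma$, so it belongs to $L(\Gamma,\sigma)[H]$. Thus $W[H]\models(*)^{++}$.
\end{proof}

\section{Open problems}

The models of Corollary \ref{forcing} can contain supercompact cardinals. However, the usual iteration for $\mathsf{MM}^{++}$ destroys $(*)^{++}$, so our results leave open the following question of Woodin \cite{WoodinStar}.

\begin{question}
Is $\mathsf{MM}^{++}$ consistent with $(*)^{++}$?
\end{question}

The sets of reals in our models are determined because they resemble universally Baire sets of $V$. The proof does not make them universally Baire in the symmetric extension.

\begin{question}
Do large cardinals imply that $V$ has a symmetric extension in which $\AD$ holds and every set of reals is universally Baire?
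\end{question}

\begin{question}
How many Woodin cardinals are needed to prove that some symmetric extension of $V$ satisfies $\AD$? Do infinitely many suffice?
\end{question}

\begin{thebibliography}{99}

\bibitem{AS} D. Asper\'o and R. Schindler, Martin's Maximum$^{++}$ implies Woodin's axiom $(*)$, \emph{Ann. of Math.} 193 (2021).

\bibitem{BKW} J. Bagaria, P. Koellner and W. H. Woodin, Large cardinals beyond choice, \emph{Bull. Symb. Log.} 25 (2019).

\bibitem{FV} S. Feferman and R. L. Vaught, The first order properties of products of algebraic systems, \emph{Fund. Math.} 47 (1959).

\bibitem{FMW} Q. Feng, M. Magidor and W. H. Woodin, Universally Baire sets of reals, in \emph{Set Theory of the Continuum}, Springer, 1992.

\bibitem{Grigorieff} S. Grigorieff, Intermediate submodels and generic extensions in set theory, \emph{Ann. of Math.} 101 (1975).

\bibitem{Koschat} L. Koschat, Weak Sealing for the Chang-plus model over uB, arXiv:2612.47425.

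\bibitem{Larson} P. B. Larson, \emph{The Stationary Tower}, American Mathematical Society, 2004.

\bibitem{LarsonAD} P. B. Larson, \emph{Extensions of the Axiom of Determinacy}, American Mathematical Society, 2023.

\bibitem{LSW} P. B. Larson, G. Sargsyan and T. Wilson, A model of the Axiom of Determinacy in which every set of reals is universally Baire, \emph{Forum Math. Sigma} (2025).

\bibitem{IT} D. A. Martin and J. R. Steel, Iteration trees, \emph{J. Amer. Math. Soc.} 7 (1994).

\bibitem{MW} D. A. Martin and W. H. Woodin, Weakly homogeneous trees, in \emph{Games, Scales, and Suslin Cardinals: The Cabal Seminar, Volume I}, Cambridge University Press, 2008.

\bibitem{MullerSargsyan} S. M\"uller and G. Sargsyan, Towards a generic absoluteness theorem for Chang models, \emph{Adv. Math.} (2025).

\bibitem{Neeman} I. Neeman, Inner models in the region of a Woodin limit of Woodin cardinals, \emph{Ann. Pure Appl. Logic} 116 (2002).

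\bibitem{NS} I. Neeman and J. R. Steel, Counterexamples to the unique and cofinal branches hypotheses, \emph{J. Symb. Log.} 71 (2006).

\bibitem{Poveda} A. Poveda, The failure of the Ultimate-$L$ conjecture, arXiv:2612.36019.

\bibitem{ST} G. Sargsyan and N. Trang, The exact consistency strength of the generic absoluteness for the universally Baire sets, arXiv preprint, 2021.

\bibitem{Schlutzenberg} F. Schlutzenberg, On the consistency of ZF with an elementary embedding from $V_{\lambda+2}$ into $V_{\lambda+2}$, \emph{J. Math. Log.}, doi:10.1142/S0219061324500132.

\bibitem{Solovay} R. M. Solovay, The independence of DC from AD, in \emph{Cabal Seminar 76--77}, Springer, 1978.

\bibitem{DMT} J. R. Steel, The derived model theorem, in \emph{Logic Colloquium 2006}, Cambridge University Press, 2009.

\bibitem{Outline} J. R. Steel, An outline of inner model theory, in \emph{Handbook of Set Theory}, Springer, 2010.

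\bibitem{SteelBook} J. R. Steel, \emph{A Comparison Process for Mouse Pairs}, Cambridge University Press, 2022.

\bibitem{WoodinBook} W. H. Woodin, \emph{The Axiom of Determinacy, Forcing Axioms, and the Nonstationary Ideal}, second edition, de Gruyter, 2010.

\bibitem{SEM} W. H. Woodin, Suitable extender models I, \emph{J. Math. Log.} 10 (2010).

\bibitem{WoodinStar} W. H. Woodin, The equivalence of Axiom $(*)^+$ and Axiom $(*)^{++}$, \emph{J. Math. Log.}

\end{thebibliography}

\end{document}
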